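# Ricci flow from spaces with rough conical singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study compact three-dimensional spaces with isolated singularities that are conical only to first order. No curvature bound is assumed, and tangent cones need not be smooth or unique. We prove that a smooth noncollapsed Ricci flow with curvature bounded by $C/t$ starts from such a space if and only if the links have no conformally long necks. Its tangent flows are then gradient expanders. In dimensions $n\ge6$ the same method gives flows from isolated conical singularities of positive isotropic curvature.

## 1. Introduction

The Ricci flow $\partial_tg=-2\operatorname{Ric}(g)$ can be started from any smooth closed manifold, for a time controlled by the initial curvature. This paper concerns initial spaces for which no such control is available.

Most existence results for singular data assume a lower curvature bound and noncollapsing [Si, BCW, ST, La]. Small $L^\infty$ perturbations are also allowed: see Koch–Lamm [KL], Deruelle–Lamm [DL], and Chan–Lavoyer–Lee [CLL], who perturb flows with almost weakly PIC1 curvature. In dimension two, Topping–Yin [TY] show that a conformal structure and a nonatomic measure suffice.

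Gianniotis–Schulze [GS] flow spaces with isolated singularities that are $C^4$-asymptotic to cones over $(S^{n-1},\gamma)$ with $\operatorname{Rm}(\gamma)\ge1$. They glue in Deruelle's expanders [De]. There are versions for edges [Lv] and for Kähler spaces [CHL], and Bamler–Chen [BC] construct four-dimensional expanders from cones of nonnegative scalar curvature. These gluing constructions need a fixed model cone and an expander for it.

In dimension three we dispense with the curvature condition, the model cone and the expander.

**Definition 1.1.** A compact connected space $Z$ has *isolated weakly conical singularities* at $z_1,\dots,z_m$ if the following hold.

1. $Z$ is the completion of a smooth Riemannian three-manifold $(Z_{\rm reg},g_Z)$, where $Z_{\rm reg}=Z\setminus\{z_1,\dots,z_m\}$.
2. There is a continuous function $F_0$ on $Z$, zero at the $z_i$ and smooth and positive on $Z_{\rm reg}$, with
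$$|\nabla^2F_0-\tfrac12g_Z|+\big|\,|\nabla F_0|^2/F_0-1\big|\to0\quad\text{as }F_0\to0.\tag{1.1}$$
3. For small $c$, the set $\{F_0=c\}$ consists of one two-sphere around each $z_i$. These spheres, with the metric induced by $g_Z/4c$, are the *links*. Their areas lie in a compact subset of $(0,\infty)$.

The typical example is $g_Z=dr^2+r^2\gamma_r$ and $F_0=r^2/4$, with $|r\partial_r\gamma_r|_{\gamma_r}\to0$. No derivative of $\gamma_r$ along the sphere is controlled.

The *modulus* of an annulus is the reciprocal of the energy of the harmonic function with boundary values $0$ and $1$.

**Definition 1.2.** A metric on $S^2$ is *$\Lambda$-neckless* if every smoothly bounded annulus of modulus at least $\Lambda$ has at least as much area as the smaller of its two complementary discs.

**Theorem 1.1.** *Let $Z$ have isolated weakly conical singularities. The links are $\Lambda$-neckless for some $\Lambda$ and all small $c$ if and only if there is a smooth Ricci flow $(M,g(t))_{t\in(0,T]}$ on a closed manifold such that:*

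1. *there is an open embedding $\Psi:Z_{\rm reg}\to M$ with $\Psi^*g(t)\to g_Z$ in $C^\infty_{\rm loc}$ as $t\to0$;*
2. *$|\operatorname{Rm}(g(t))|\le A/t$ and $\operatorname{inj}(g(t))\ge\sqrt t/A$ for some constant $A$.*

*If the links are $\Lambda$-neckless with areas in $[\Lambda^{-1},\Lambda]$, the flow can be chosen so that $A$ depends only on $\Lambda$, $M$ is homeomorphic to $Z$, and:*

3. *$(M,g(t))\to Z$ in the Gromov–Hausdorff sense as $t\to0$;*
4. *for $t_k\searrow0$ and $p_k\notin\operatorname{Im}\Psi$, a subsequence of $(M,t_k^{-1}g(t_kt),p_k)$ converges smoothly to the flow of a complete gradient expander on $\mathbb R^3$. If the corresponding singularity is asymptotic to a cone in the sense of [GS], the expander is asymptotic to that cone.*

Suppose every simple closed curve satisfies $\text{length}^2\ge\Lambda^{-1}(\text{smaller enclosed area})$. Applying Cauchy–Schwarz to the level curves of the harmonic function shows that the metric is $\Lambda$-neckless. So the theorem applies to every family $\gamma_r$ that is uniformly bi-Lipschitz to the round metric and has $r\partial_r\gamma_r\to0$. In particular:

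- It applies to every three-dimensional singularity over a sphere in the sense of [GS], with no condition on the link metric.
- The curvature of $g_Z$ may blow up arbitrarily fast, with either sign.
- The family $\gamma_r$ may wander forever, so subsequences are needed in (4). Any uniformly elliptic measurable metric can occur as an almost everywhere limit of links.

On the other hand, if $\gamma_r$ slowly develops longer and longer necks between two bulbs, no flow satisfies (1) and (2).

Smallness in (1.1) is enough for existence.

**Theorem 1.2.** *Given $\Lambda$ there is $\varepsilon>0$ with the following property. If the links are $\Lambda$-neckless with areas in $[\Lambda^{-1},\Lambda]$, and the quantity in (1.1) is at most $\varepsilon$ near the singular points, then there is a flow satisfying (1)–(3).*

In higher dimensions we weaken the curvature hypothesis of [GS].

**Theorem 1.3.** *Let $n\ge6$. Let $Z$ have isolated conical singularities in the sense of [GS, Definition 1.1], modelled on cones over $(S^{n-1},\gamma_i)$ that have positive isotropic curvature away from the tip. Then there is a flow satisfying (1)–(3). Every tangent flow as in (4) is a gradient expander asymptotic to the corresponding cone.*

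The hypothesis says that $\operatorname{Rm}(\gamma_i)-\mathrm I$ is PIC1. The expanders of [De, CLL] require it to be weakly PIC2. We do not treat $n=4,5$, the borderline case of nonnegative isotropic curvature, or uniqueness of the flows.

As in [GS], we smooth the singularity at a small scale and prove estimates independent of that scale. We smooth it by deforming the link slowly to the round sphere. We then solve the heat equation for $F$ and estimate the tensor
$$P=\nabla^2F-t\operatorname{Ric}-\tfrac12g,$$
which vanishes on expanders. Its evolution is linear, so no gauge is needed. This tensor was used to detect expanders under curvature conditions in [CLP].

**Outline.** Section 2 collects identities. Section 3 proves the a priori estimate, assuming two lemmata that are established in Section 4. Section 5 proves Theorems 1.1 and 1.2, and Section 6 proves Theorem 1.3.

## 2. Preliminaries

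### 2.1. Standard facts

A flow is *$A$-controlled* at $(x,t)$ if $|\operatorname{Rm}|\le A/t$ and $\operatorname{inj}\ge\sqrt t/A$ there. We use Shi's estimates, interior parabolic estimates, Hamilton's compactness theorem and the Cheeger–Gromov–Taylor injectivity radius estimate freely. We also use the following results.

- *Pseudolocality* [Pe, §10.3]. If a closed flow has $|\operatorname{Rm}|\le r^{-2}$ on $B(x,r)$ and $\operatorname{inj}(x)\ge r$ at time $t_0$, then $|\operatorname{Rm}|\le Cr^{-2}$ on $B(x,r/C)\times[t_0,t_0+r^2/C]$.
- *Hamilton–Ivey pinching* [Ha]. A closed three-dimensional flow starting at time $0$ satisfies $R\ge-3/2t$ and $t|\operatorname{Rm}|\le C(1+t|R|)$.
- *Simon's estimate* [Si]. Suppose a complete flow of bounded curvature in dimension at most three starts with $\operatorname{Ric}\ge-1$ and unit balls of volume at least $v$. Then $|\operatorname{Rm}|\le C(v)/t$ for $t\le\tau(v)$.

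Write $\operatorname{Rm}(h)_{ij}=R_{ikjl}h_{kl}$, where $R_{1212}$ is a sectional curvature. Let $\nabla_t$ be the time derivative in evolving orthonormal frames. The Lichnerowicz heat equation is
$$\nabla_th=\Delta h+2\operatorname{Rm}(h).\tag{2.1}$$
It is solved by $t\operatorname{Ric}+g/2$ and by the Hessian of any solution of the heat equation. It is also solved by $\mathcal L_Xg$ whenever $\nabla_tX=\Delta X$; see [Br2].

### 2.2. The defect from an expander

Let $\partial_tF=\Delta F$. With $P$ as above, put
$$u=tR+\tfrac n2,\qquad G=F-|\nabla F|^2-tu .$$
Then $P$ solves (2.1), $\Delta F=u+\operatorname{tr}P$, and
$$(\partial_t-\Delta)G=2|\nabla^2F|^2-2|t\operatorname{Ric}+g/2|^2=2|P|^2+4\langle P,t\operatorname{Ric}+g/2\rangle.\tag{2.2}$$

In dimension three, the conformal change formula gives the curvature of $e^{2F/t}g$ on the plane with unit normal $\nu$ as
$$-e^{-2F/t}\Big(\frac R2+\frac1t+\frac{(\partial_\nu F)^2}{t^2}+\frac{\operatorname{tr}P-P(\nu,\nu)}t\Big).\tag{2.3}$$
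This is negative if $R\ge-3/2t$ and $|P|\le1/8$.

### 2.3. A spectral gap

The next proof combines Koiso's identity [Ko] with the use of scalar curvature as a weight, as in Anderson–Chow [AC].

**Lemma 2.1.** *Let $(N^3,g,f)$ satisfy $H:=\nabla^2f=\operatorname{Ric}+g/2$ and $u=R+3/2>0$. Every compactly supported symmetric two-tensor $h$ satisfies*
$$Q(h):=\int\big(|\nabla h|^2-2\langle\operatorname{Rm}(h),h\rangle\big)e^f\ge\frac14\int|h|^2e^f .$$

*Proof.* All integrals are taken against $e^fdV$. Put
$$\tau=\operatorname{tr}h,\quad D=\operatorname{div}h+h(\nabla f),\quad a=\operatorname{div}h-\nabla\tau,\quad Y=h(\nabla f)-\tau\nabla f,$$
$$c_{lm}=\epsilon_{lik}\nabla_ih_{km},\qquad b_{lm}=\epsilon_{jmn}f_jh_{ln}.$$
Commuting derivatives and using $\operatorname{Ric}-H=-g/2$ gives
$$\int|\nabla h|^2=\int|c|^2+|D|^2+\tfrac12|h|^2+\langle\operatorname{Rm}(h),h\rangle .$$
The plane normal to $\nu$ has curvature $u/2-1/4-H(\nu,\nu)$. Hence, with $\operatorname{cof}$ the cofactor matrix,
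$$\langle\operatorname{Rm}(h),h\rangle=(\tfrac u2-\tfrac14)(\tau^2-|h|^2)-2\langle H,\operatorname{cof}h\rangle .$$
We have $(\operatorname{div}\operatorname{cof}h)(\nabla f)=\langle c,b\rangle$ and $|b|^2+2\operatorname{cof}h(\nabla f,\nabla f)=|Y|^2$. Integrating $\langle\nabla^2f,\operatorname{cof}h\rangle$ by parts therefore yields
$$Q(h)=\int|c-b|^2-|Y|^2+|D|^2+(\tfrac14+\tfrac u2)|h|^2+(\tfrac14-\tfrac u2)\tau^2 .$$

The skew part of $c-b$ has squared norm $\frac12|a-Y|^2$. Moreover
$$\tfrac12|a-Y|^2-|Y|^2=|a|^2-\tfrac12|D-p|^2,\qquad p:=\nabla\tau+\tau\nabla f .$$
Integration by parts gives
$$\int|p|^2=\int|\nabla\tau|^2-u\tau^2,\qquad\int\langle D,p\rangle=\int\langle a,\nabla\tau\rangle+|\nabla\tau|^2-\tau\langle H,h\rangle .$$
Consequently
$$Q(h)\ge\int|a+\tfrac12\nabla\tau|^2+\tfrac12|D|^2+\tfrac14(|\nabla\tau|^2+\tau^2)-\tau\langle H,h\rangle+(\tfrac u2+\tfrac14)|h|^2 .$$

The positive function $u$ solves $\Delta u+\langle\nabla f,\nabla u\rangle=u-2|H|^2$. Therefore $\int|\nabla\tau|^2+\tau^2\ge\int2|H|^2\tau^2/u$, and so
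$$Q(h)\ge\int\frac{|\tau H-uh|^2}{2u}+\frac14|h|^2 .\qquad\square$$

### 2.4. Total curvature of discs

We write $|\cdot|$ for length or area.

**Lemma 2.2.** *Let $S^2$ carry a metric with $K\ge-1/s$, and let $\Omega$ be a smooth disc. With a universal constant $C$,*
$$-C|\partial\Omega|/\sqrt s\le\int_\Omega K\le4\pi+C|\partial\Omega|/\sqrt s .$$
*If $\Omega$ contains a point at distance at least $\sqrt s/2$ from $\partial\Omega$, then $\int_\Omega K\ge2\pi-C|\partial\Omega|/\sqrt s$.*

*Proof.* Take $s=1$. Let $\Omega'$ be the complementary disc and $k=\int_{\Omega'}K-2\pi$. Let $a(r)$ be the area of the points of $\Omega$ within distance $r$ of $\Omega'$.

The $r$-neighbourhood of $\Omega'$ is connected, so its Euler characteristic is at most one until it fills the sphere. The Fiala–Hartman inequality [Hr] then gives $a''\le-k+a$ in the sense of distributions. Hence, up to that radius,
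$$0\le a(r)\le|\partial\Omega|\sinh r-k(\cosh r-1).$$
If $r=1/2$ is reached, then $k\le C|\partial\Omega|$, which is the last assertion. Otherwise either $k\le0$ or $|\Omega|\le C|\partial\Omega|$, and in both cases $\int_\Omega K\ge-C|\partial\Omega|$. The upper bound follows by exchanging the two discs. $\square$

## 3. Flowing almost conical metrics

**Definition 3.1.** The class $\mathcal M(\varepsilon,\Lambda,c_1)$ consists of closed three-manifolds $(M,g_0)$ with a smooth function $F_0\ge0$ such that:

- $\mathcal B=\{F_0\le4c_1\}$ is a disjoint union of balls, and $F_0$ has exactly one zero in each;
- the other level sets of $F_0$ in each ball are $\Lambda$-neckless spheres, the one at level $c$ having area between $4c/\Lambda$ and $4\Lambda c$;
- $|\nabla^2F_0-g_0/2|\le\varepsilon$ and $|F_0-|\nabla F_0|^2|\le\varepsilon F_0$ on $\mathcal B$.

Let $g(t)$ and $F(t)$ be the Ricci flow and the heat flow of these data.

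**Theorem 3.1.** *Given $\Lambda$ there are $A,\Gamma,\varepsilon_0$ with the following property. Let $(M,g_0,F_0)\in\mathcal M(\varepsilon,\Lambda,c_1)$ with $\varepsilon\le\varepsilon_0$. There is $T>0$, depending only on $\varepsilon$, $c_1$ and the data on $\{F_0\ge c_1/2\}$, such that for $t\le T$:*

1. *the flow exists and is $A$-controlled;*
2. *$|P|\le\sqrt\varepsilon$ and $|G|\le C(A)\sqrt\varepsilon\,(F+t)$ on $\mathcal B$;*
3. *for $\Gamma t\le c\le2c_1$, each component of $\{F(t)\le c\}$ is a ball of diameter at most $A\sqrt c$.*

Where $F\gg t$, the flow almost splits off a line. We describe this as follows. Let $z$ solve the heat equation on a closed three-dimensional flow. An *$(A,B)$-slab* is a set
$$\mathcal S=\{(x,t):|z-z_*|\le\varrho,\ 0<t\le t_0\}$$
on which
$$|\operatorname{Rm}|\le A/t,\qquad\tfrac14\le|\nabla z|\le4,\qquad|\nabla^2z|\le B/\varrho .$$
We require $\mathcal S$ to be relatively compact in a region where $g$ and $z$ are smooth up to $t=0$. Put $\eta=\sqrt{t_0}/\varrho$. The surfaces $\{z(t)=z_*\}$ move by an isotopy. Let $\Sigma(t)$ be one component.

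**Lemma 3.1 (Level surfaces).** *Suppose $\Sigma(0)$ is a sphere with area between $\varrho^2/\Lambda_1$ and $\Lambda_1\varrho^2$.*

(a) *Given $\Lambda$ there is $A_0=A_0(\Lambda)\ge1$ with the following property. If $\Sigma(0)$ is $\Lambda$-neckless and $\eta\le\eta_0(A,B,\Lambda,\Lambda_1)$, then the flow is $A_0$-controlled along $\Sigma(t_0)$, and $\operatorname{diam}\Sigma(t_0)\le C(\Lambda,\Lambda_1)\varrho^2/\sqrt{t_0}$.*

(b) *If the flow is $A$-controlled on $\mathcal S$ and $\eta\le\eta_0(A,B,\Lambda_1)$, then $\Sigma(0)$ is $\Lambda$-neckless for some $\Lambda=\Lambda(A,B,\Lambda_1,\eta)$.*

It is essential that $A_0$ does not depend on $A$.

**Lemma 3.2 (Linear estimate).** *Suppose the flow is $A$-controlled on $M\times(0,t_0]$ and $\eta\le\eta_0(A,B)$. Let $h$ solve (2.1) on $\mathcal S$ and be smooth up to $t=0$. At points with $z(x_0,t_0)=z_*$,*
$$|h|(x_0,t_0)\le C_0(A)\sup_{\overline{\mathcal S}\cap\{t=0\}}|h|+C(A,B)\,\eta\sup_{\mathcal S}|h| .$$

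*Proof of Theorem 3.1.* The constants are chosen in the order $A_0,\Gamma,A,\varepsilon_0$, with $A_0$ from Lemma 3.1.

By pseudolocality and local parabolic estimates, we can choose $T\le\varepsilon c_1$ so that the following hold for $t\le T$, as long as the flow exists:

- on $\{F_0\ge c_1\}$ the flow is $1$-controlled and $|F-F_0|\le c_1/10$;
- on $\{c_1\le F_0\le4c_1\}$ we have $|P|\le2\varepsilon$ and $|G|\le2\varepsilon F$.

By the maximum principle, points with $F\ge2c_1$ lie in $\{F_0\ge c_1\}$. Also $\{F\le3c_1\}\subset\mathcal B$.

Consider the conditions

- **(H1)** the flow is $A$-controlled on $M$;
- **(H2)** it is $2A_0$-controlled on $\{F\ge\Gamma t\}$;
- **(H3)** $|P|\le\sqrt\varepsilon$ on $\mathcal B$.

They hold for a short time. We assume them on $(0,T']$ with $T'\le T$, and show that they hold strictly. This proves (1) and the bound on $P$.

**Step 1: the function $G$.** By (2.2) and the maximum principle on $\mathcal B$,
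$$|G|\le2\varepsilon F+C(A)\sqrt\varepsilon\,t .$$
Since $u\ge0$, for small $\varepsilon$ this gives on $\mathcal B$
$$tu\le2F+t,\qquad\tfrac45F-t-tu\le|\nabla F|^2\le2F+t .\tag{3.1}$$

**Step 2: improving (H2).** We first find $\kappa,A_1$, depending only on $A_0$, such that
$$|\operatorname{Rm}|\le A_1/t\quad\text{on }\{F\ge(1-\kappa)\Gamma t\}.\tag{3.2}$$

Let $t'=t/(1+\theta)$ and $c=\Gamma t'$, where $\theta=\theta(A_0)$ is small. Choose $\kappa$ with $(1+2\kappa)/(1+\theta)<1-\kappa$. If $F(y,t')\ge(1+\kappa)c$ and $\Gamma$ is large, then by (3.1) the $\sqrt{t'}$-ball about $y$ lies in $\{F(t')\ge c\}$. Pseudolocality gives $|\operatorname{Rm}|\le A_1/t$ at $y$ during $[t',t]$.

In particular $|\partial_tF|\le CA_1$ on the boundary of $\{F(t')\le(1+\kappa)c\}$. For large $\Gamma$, the maximum principle gives $F(t)\le(1+2\kappa)c$ on that set. This proves (3.2).

Now let $\Gamma t_0\le c\le2c_1$. By (3.1), (3.2) and (H3), the set $\{|F-c|\le\kappa c,\ t\le t_0\}$ is an $(A_1,B)$-slab for $z=F/\sqrt c$. Here $\varrho=\kappa\sqrt c$, $B=B(A_1)$ and $\eta\le(\kappa\sqrt\Gamma)^{-1}$.

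Fix $\Gamma=\Gamma(\Lambda)$ so large that Lemma 3.1(a) applies. Then the flow is $A_0$-controlled on $\{F\ge\Gamma t\}$. Moreover, $\{F(t)=\Gamma t\}$ consists of one sphere of diameter at most $C(\Lambda)\sqrt t$ in each ball of $\mathcal B$.

**Step 3: improving (H1).** Let $U$ be a component of $\{F(t)\le\Gamma t\}$. It is bounded by one of these spheres, so it is a ball. By (3.1) and Hamilton–Ivey pinching, $|\operatorname{Rm}|\le C\Gamma/t$ on $U$.

The metric $\hat g=e^{2F/t}g$ is negatively curved on $U$ by (2.3). The second fundamental form of $\partial U$ for $\hat g$ is a positive multiple of $\nabla^2F+|\nabla F|^2g/t$, which is positive if $\Gamma$ was chosen large. So $(U,\hat g)$ is a CAT(0) space.

Every interior point lies on a geodesic with both ends on $\partial U$, and distance functions are convex. Hence $\operatorname{diam}_{\hat g}U\le\operatorname{diam}_{\hat g}\partial U$. Since $g\le\hat g\le e^{2\Gamma}g$, we obtain $\operatorname{diam}_gU\le C(\Lambda)\sqrt t$.

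Volume comparison from $\partial U$ now gives $\operatorname{inj}\ge\sqrt t/C(\Lambda)$ on $U$. So (H1) is strict for a suitable $A=A(\Lambda)$. Assertion (3) follows by moving along $\nabla F$, since $|\nabla F|^2\ge F/4$ on $\mathcal B\cap\{F\ge\Gamma t\}$.

**Step 4: improving (H3).** Let $m(\lambda)$ be the supremum of $|P|$ over the points of $\mathcal B\times(0,T']$ with $F\ge\lambda t$. Apply Lemma 3.2 to the slabs $\{|F-c|\le c/2\}$. For $\lambda\ge\lambda_0(A)$ we get
$$m(2\lambda)\le C\varepsilon+C\lambda^{-1/2}m(\lambda),\qquad C=C(A).\tag{3.3}$$

Suppose that equality is attained in (H3) along a sequence of examples with $\varepsilon_i\to0$. By (3.3) it is attained at points with $F\le Ct$ and $t>0$. Rescale these times to $1$. The boundary of $\mathcal B$ recedes to infinity, because $T\le\varepsilon_ic_1$.

A subsequence converges to a complete noncompact $A$-controlled flow for $t\in(0,1]$, with $P=0$ and $G=0$. The tensors $P_i/\sqrt{\varepsilon_i}$ converge to a bounded nonzero solution $h$ of (2.1).

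Put $f=F/t$. Each $(g(t)/t,f)$ is a gradient expander. By (3), $f$ is proper and grows quadratically in $\operatorname{dist}/\sqrt t$. We have $u>0$, since otherwise the strong maximum principle would give $\nabla^2f\equiv0$, and then $G=0$ would make $f$ constant.

By (3.3), $\sup_{\{f>\lambda\}}|h|$ decays faster than every power of $\lambda$. Choose $b$ with $t(\partial_t-\Delta)|h|\le(b/2-1)|h|$. Since $t(\partial_t-\Delta)f=-f$ and $t|\nabla f|^2=f-u$, both $e^{-3f/4}$ and $t^{-1}f^{-b}$ are supersolutions of this inequality where $f$ is large. Compare $|h|$ on $[t',1]$ with
$$Ce^{-3f/4}+C(t'/t)f^{-b}$$
and let $t'\to0$. This gives $|h|\le Ce^{-3f/4}$. Interior estimates then give $\sqrt t\,|\nabla h|\le Ce^{-2f/3}$.

It follows that
$$E(t)=t^{-3/2}\int|h|^2e^f\,dV$$
is bounded, and that Lemma 2.1 applies to $h$. The function $t^{-3/2}e^f$ solves the conjugate heat equation, so $E'\le-E/2t$. Thus $\sqrt t\,E$ is nonincreasing and tends to zero as $t\to0$. Hence $h=0$, a contradiction. $\square$

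## 4. Proofs of Lemmata 3.1 and 3.2

### 4.1. The almost product structure

Rescale so that $t_0=1$ and $\eta=1/\varrho$. We work on the smaller slab $|z-z_*|\le3\varrho/4$. Interior estimates for $\nabla^2z$, which solves (2.1), give
$$|\nabla^{j+2}z|\le C\eta\,t^{-j/2}.$$

Let $\nu=\nabla z/|\nabla z|$. The Ricci identity gives $\operatorname{Rm}(\cdot,\cdot,\cdot,\nu)=O(\eta t^{-1/2})$. Also $\nabla\nu=O(\eta)$ and $\nabla_t\nu=O(\eta t^{-1/2})$. In these bounds each further spatial derivative costs a factor $t^{-1/2}$.

The level surfaces of $z$ have second fundamental form and normal speed $O(\eta)$. By the Gauss equation, their metrics $\gamma(t)$, pulled back by the normal motion, satisfy
$$\partial_t\gamma=-2K\gamma+\mathcal E,\qquad|\nabla^j\mathcal E|\le C\eta\,t^{-(1+j)/2}.$$
Hence $\partial_tK=\Delta K+2K^2+O(\eta t^{-3/2})$. The surfaces are closed, so the maximum principle applies. For some $\theta\le C\eta$ we obtain
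$$|\mathcal E|\le\theta t^{-1/2},\qquad K\ge-\frac{1+\theta\sqrt t}{2t}.\tag{4.1}$$

### 4.2. Level surfaces

Call a smooth family $\gamma(s)$, $s\in[0,1]$, on $S^2$ an *almost Ricci flow* if $\partial_s\gamma=-2K\gamma+\mathcal E$ and (4.1) holds with $\theta\le1/100$. For such a family:

- $K\ge-1/s$, and $\gamma(s)\ge\frac s2\gamma(1)$;
- Dirichlet energies, and hence moduli, change by at most a factor $2$;
- for a time-independent $\psi\ge0$,
$$\Big|\frac d{ds}\int\psi\,dA+2\int\psi K\,dA\Big|\le\theta s^{-1/2}\int\psi\,dA .\tag{4.2}$$

We need an estimate for annuli. Let $t\le1$. Let $\mathcal A$ be an annulus that has modulus $L\ge1$ and area $a$ at some time in $[0,t]$. Let $\varphi:\mathcal A\to[0,1]$ be its harmonic function at that time, with level circles $\sigma_\lambda$.

Put $\psi=\varphi^2(1-\varphi)^2$ and $b(s)=\int_{\mathcal A}\psi\,dA_s$. Each superlevel set of $\psi$ is the complement of two discs. By Lemma 2.2 and the coarea formula,
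$$\Big|\int\psi K\Big|\le C+Cs^{-1/2}\int|\nabla\psi|\le C+C\sqrt{b/s}.$$
Integrating (4.2) gives $b\le C(a+t)$ on $[0,t]$. So for $s\le t$,
$$|\{\tfrac14\le\varphi\le\tfrac34\}|_s\le C(a+t),\qquad\int_{1/4}^{3/4}|\sigma_\lambda|_s\,d\lambda\le C\sqrt{(a+t)/L}.\tag{4.3}$$
In particular, every subinterval of $[\frac14,\frac34]$ of length $\frac1{12}$ contains a $\lambda$ with
$$\int_0^t|\sigma_\lambda|_s\,\frac{ds}{\sqrt s}\le C\sqrt{t(a+t)/L}.\tag{4.4}$$

**Lemma 4.1.** *Let $\gamma(s)$ be an almost Ricci flow.*

(a) *If $\gamma(0)$ is $\Lambda$-neckless with area at least $a_0(\Lambda)$, then the unit balls of $\gamma(1)$ have area at least $v(\Lambda)>0$.*

(b) *If $\gamma(s)$ is $A$-controlled and $\gamma(0)$ has area between $a_0(A)$ and $a_1$, then $\gamma(0)$ is $\Lambda(A,a_1)$-neckless.*

*Proof.* (a) Otherwise there is a sequence whose total areas tend to infinity, while some unit balls at time $1$ have area tending to zero. Since $K\ge-1$, a subsequence of the pointed surfaces collapses to a line or a half-line.

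By Yamaguchi's fibration theorem [Ya], they fibre by short circles over a long segment of the limit. This gives annuli $\mathcal A$ with area tending to zero and modulus $L\to\infty$. Each complementary disc contains a point at distance at least $1$ from $\mathcal A$.

Choose circles $\sigma_1,\sigma_2$ as in (4.4) with $t=1$, at levels in $[\frac14,\frac13]$ and $[\frac23,\frac34]$. Let $\Omega$ be either disc bounded by $\sigma_j$. At each time $s$ it contains a point at distance at least $\sqrt s/2$ from $\sigma_j$. Lemma 2.2 and (4.2) give
$$\frac d{ds}|\Omega|_s\le-4\pi+C|\sigma_j|_s/\sqrt s+\theta s^{-1/2}|\Omega|_s .$$
By (4.4), $|\Omega|_0\ge1$ for large $L$.

At time $0$, the annulus between $\sigma_1$ and $\sigma_2$ has modulus at least $L/6$. By (4.3) it has area at most $C$. Cut it into $\lfloor L/6\Lambda\rfloor$ annuli of modulus at least $\Lambda$. Each has area at least $1$, because $\gamma(0)$ is neckless. This is impossible for large $L$.

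(b) Suppose that at time $0$ an annulus of modulus $L\ge1$ has area less than $a$, where $a$ is the area of its smaller complementary disc. We bound $L$. Constants may now depend on $A$ and $a_1$.

Take $t=a/a_1$ and a circle $\sigma$ as in (4.4). Then
$$\int_0^t|\sigma|_ss^{-1/2}\,ds\le Ca/\sqrt L .$$
Let $\alpha(s)$ be the smaller of the two areas bounded by $\sigma$, so that $\alpha(0)\ge a$.

If $|\sigma|_s<\sqrt s/A$, then $\sigma$ bounds a disc of area at most $C|\sigma|_s^2$. This is the smaller disc when $a_0(A)$ is large, and its total curvature is $O(|\sigma|_s/\sqrt s)$. If $|\sigma|_s\ge\sqrt s/A$, Lemma 2.2 gives the same bound on the total curvature. So in both cases
$$|\alpha'|\le C|\sigma|_s/\sqrt s+\theta s^{-1/2}\alpha .$$

There is $s\in[t/2,t]$ with $|\sigma|_s\le C\sqrt{a/L}$. For large $L$ this forces $\alpha(s)\le Ca/L$. Integrating back to time $0$ gives $a\le Ca/\sqrt L$, which bounds $L$. $\square$

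*Proof of Lemma 3.1.* For small $\eta$, the metrics on $\Sigma(t)$ form an almost Ricci flow, with total area comparable to $\eta^{-2}$. Flowing along $\nu$ identifies a neighbourhood of $\Sigma(t)$ with a product, up to a factor $1+O(\eta)$. So lower area bounds for balls in $\Sigma(t)$ are equivalent to lower volume bounds for ambient balls.

Part (b) now follows from Lemma 4.1(b).

For (a), apply Lemma 4.1(a) after rescaling each time $s\le1$ to $1$. Balls of radius $\sqrt s$ in $\Sigma(s)$ then have area at least $v(\Lambda)s$. Along any sequence with $\eta\to0$, the flows based on $\Sigma(1)$ subconverge smoothly for $s\in(0,1]$. The limit is the product of $\mathbb R$ with a complete two-dimensional flow, which has bounded curvature on compact time intervals, $K\ge-1/2s$, and the same area bounds.

Simon's estimate, started shortly before time $1$, controls this limit at time $1$ in terms of $v(\Lambda)$ alone. This gives $A_0(\Lambda)$. The diameter bound follows from the area bounds. $\square$

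### 4.3. Proof of Lemma 3.2

Here $C_0$ depends only on $A$, while $C$ may also depend on $B$. Norms $\|\cdot\|$ are $L^1$ norms at the indicated time.

Fix a unit tensor at $(x_0,1)$. Let $q$ be the solution on $M\times(0,1)$ of the adjoint equation
$$-\nabla_tq=\Delta q+2\operatorname{Rm}(q)-Rq\tag{4.5}$$
whose final value is this tensor times a Dirac mass. Kato's inequality gives the crude bound $\|q(s)\|\le s^{-a}$, with $a=a(A)\ge1$.

Let $\chi$ be a cutoff function of $(z-z_*)/\varrho$, equal to $1$ near $z_*$ and supported in $|z-z_*|\le\varrho/2$. Put $\lambda=3+12a$. For $s_0>0$ put
$$\mathcal N=\sup_{s_0\le s<1}\|\chi^\lambda q(s)\| .$$
We claim that $\mathcal N\le C_0$, independently of $s_0$.

**Cutoff errors.** On a parabolic ball of radius $\sqrt s$, the function $\chi$ varies by at most $\sqrt s$. We also have
$$\chi^{\lambda-3}\le s^{-1/4}\chi^\lambda+s^{a}.$$
Interior estimates for (4.5) and the crude bound therefore give
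$$s^{j/2}\|\chi^{\lambda-3}\nabla^jq(s)\|\le C_0s^{-1/4}(1+\mathcal N)\qquad(j\le2,\ s_0\le s\le\tfrac12).\tag{4.6}$$

Decompose $\chi^\lambda q=q_1+q_2+q_3$ orthogonally. Here $q_1$ consists of the components involving $\nu$, $q_2$ is a multiple of $g-\nu\otimes\nu$, and $q_3$ is tangential and trace-free. Up to errors $O(\eta s^{-1/2})$, the operator $2\operatorname{Rm}$ acts on these three parts as $0$, $R$ and $-R$.

By §4.1 and (4.6), each $q_i$ solves (4.5) with a source term $E_i$ satisfying
$$\|E_i\|+\sqrt s\,\|\nabla E_i\|\le e(s):=C\eta\,s^{-3/4}(1+\mathcal N).$$
The function $e$ is integrable. For $s\in[\frac14,\frac12]$, the $q_i$ and their first two derivatives have norm at most $C_0$. We estimate each $q_i$ backwards from $s=\frac12$.

**Normal components.** Kato's inequality and $\partial_sdV=-R\,dV$ give $-\frac d{ds}\|q_1\|\le Ce$.

**The trace.** By (4.1), the function $\Phi=1+sR+C\eta\sqrt s$ is nonnegative on the support of $\chi$. There $2|\operatorname{Ric}|^2=R^2+O(\eta s^{-3/2})$, so
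$$(\partial_s-\Delta-R)\Phi=O(\eta s^{-1/2}).$$
Put $m=\|q_2\|$ and $m_0=\|\Phi q_2\|$. Up to a source of norm at most $Ce$, we have $-\partial_s|q_2|\le\Delta|q_2|$. Hence
$$-m_0'\le Ce,\qquad-m'\le\int R|q_2|+Ce\le\frac{m_0-m}s+Ce .$$
The second inequality says that $-(m/s)'\le m_0/s^2+Ce/s$. Integrating both inequalities gives $m\le C_0+C\int_0^1e$.

**The trace-free part.** Let $p=\operatorname{div}q_3$. The map $X\mapsto\mathcal L_Xg$ carries solutions of $\nabla_tX=\Delta X$ to solutions of (2.1). By duality,
$$-\nabla_tp=\Delta p-Rp+\operatorname{div}E_3 .$$
The homogeneous equation is an $L^1$ contraction backwards in time. Therefore
$$\|p(s)\|\le C_0+C\int_s^{1/2}e(\sigma)\sigma^{-1/2}d\sigma\le C_0+C\sqrt s\,e(s).$$
The interior gradient estimate on $[s,2s]$ then gives
$$\|\nabla p(s)\|\le C_0s^{-1/2}+Ce(s).$$

A trace-free tensor $k$ on a surface satisfies $\Delta k=2(\nabla\operatorname{div}k)^\circ+2Kk$, where $\circ$ denotes the symmetric trace-free part. Applying this on the level surfaces gives, up to an error of norm at most $Ce$,
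$$-\nabla_tq_3=\nabla^2_{\nu,\nu}q_3+2(\nabla p)^\circ-Rq_3 .$$
The last term cancels the variation of the volume form. By Kato's inequality along $\nu$, the first term contributes at most
$$\int\nabla^2_{\nu,\nu}|q_3|=\int|q_3|\operatorname{div}\operatorname{div}(\nu\otimes\nu)\le Ce .$$
Hence $-\frac d{ds}\|q_3\|\le C_0s^{-1/2}+Ce$.

**Conclusion.** Adding the three estimates gives $\mathcal N\le C_0+C\eta(1+\mathcal N)$. This proves the claim for small $\eta$.

Finally, $|\nabla h|\le Cs^{-1/2}\sup_{\mathcal S}|h|$ on the support of $\chi$. By (4.6), and by the crude bound for $s\ge\frac12$,
$$\Big|\frac d{ds}\int\chi^\lambda\langle h,q\rangle\Big|\le C\eta\,s^{-3/4}\sup_{\mathcal S}|h| .$$
Integrating over $(0,1)$ proves the lemma. $\square$

## 5. Flowing metrics with conical singularities

In §§5.1–5.4 the links are $\Lambda$-neckless with areas in $[\Lambda^{-1},\Lambda]$.

### 5.1. The approximating sequence

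We first join each link $\gamma$ to a unit round metric through $\Lambda'$-neckless metrics with areas in $[1/\Lambda',\Lambda']$, where $\Lambda'=\Lambda'(\Lambda)$.

Run the two-dimensional Ricci flow $\gamma(s)$ from $\gamma$. By Lemma 4.1(a) and Simon's estimate, it is $C(\Lambda)$-controlled for $s\le s_1(\Lambda)$. Apply Lemma 4.1(b) to its rescaled time translates. This shows that the metrics $\gamma(s)$, $s\le s_1/2$, are uniformly neckless. The metric $\gamma(s_1/2)$ has uniformly bounded geometry and area. By Cheeger–Gromov compactness it is uniformly bi-Lipschitz to some unit round metric, and we finish the path linearly.

Near $z_i$, put $r=2\sqrt{F_0}$ and use the gradient lines of $F_0$ as coordinates. Then
$$g_Z=N^2dr^2+r^2\gamma_r,\qquad\nabla F_0=\frac r{2N^2}\partial_r .$$
Computing $\frac12\mathcal L_{\nabla F_0}g_Z$ shows that the quantity in (1.1), when small, is comparable to
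$$|N-1|+r|\nabla N|+|r\partial_r\gamma_r|_{\gamma_r}.\tag{5.1}$$

Let $r_k\to0$. We modify the metric in three stages.

1. On $[r_k,2r_k]$, use a cutoff in $r/r_k$ to deform $N$ to $1$.
2. On $[r_k/2,r_k]$, reparametrise $\gamma_r$ so that it becomes constant.
3. For smaller $r$, follow the path to the round metric so slowly that $|r\partial_r\gamma_r|\le1/k$.

The first two stages increase (5.1) by at most a universal factor. The resulting metric is flat near $r=0$, and so defines a smooth closed manifold $M_k$ homeomorphic to $Z$.

Fix $\varepsilon>0$ and assume (1.1). If $c_1$ is small, then $M_k\in\mathcal M(\varepsilon,\Lambda',c_1)$ for all large $k$. Under the hypothesis of Theorem 1.2, the same holds with $\varepsilon=\varepsilon_0(\Lambda')$.

### 5.2. The limit and the map $\Psi$

Theorem 3.1 gives $A$-controlled flows on $M_k\times(0,T]$, with $A$ and $T$ independent of $k$ and with bounded diameter. A subsequence converges to a flow $(M,g(t))_{t\in(0,T]}$ with $M$ diffeomorphic to $M_k$. The functions $F$ converge as well. This proves (2).

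On each compact subset of $Z_{\rm reg}$, pseudolocality and Shi's estimates give uniform bounds for all derivatives of the approximating flows up to $t=0$. As in [GS, §5], the inclusions into $M_k$ therefore subconverge to an open embedding $\Psi$. Moreover $\Psi^*g(t)\to g_Z$ and $\Psi^*F(t)\to F_0$ locally smoothly. This proves (1).

### 5.3. Gromov–Hausdorff convergence

Fix a small $c$. For small $t$, the maximum principle gives $F(t)\le2c$ on $M\setminus\Psi(\{F_0\ge c\})$. By Theorem 3.1(3), each of the $m$ components of this set has diameter at most $C\sqrt c$. The same holds for the components of $\{F_0<c\}\subset Z$, as one sees by following $\nabla F_0$.

Collapsing these components to points changes distances by at most $Cm\sqrt c$. The collapsed spaces converge as $t\to0$, by (1). Letting $c\to0$ proves (3), and with it Theorem 1.2.

### 5.4. Tangent flows

Under (1.1), Theorem 3.1 applies to the same approximating sequence for every $\varepsilon$. Hence $P\to0$ and $G/(F+t)\to0$ as $F+t\to0$.

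If $p\notin\operatorname{Im}\Psi$, then $F(p,t)\to0$ as $t\to0$. Since $\partial_tF$ is bounded, $F(p,t)\le Ct$. The rescalings in (4) therefore subconverge to a complete flow with $P=G=0$. This is the flow of a gradient expander with potential $F/t$. By Theorem 3.1(3) it is exhausted by balls with a product end, so it is diffeomorphic to $\mathbb R^3$.

Suppose the singularity is asymptotic to a cone. We may then take $F_0=r^2/4$ in the cone coordinates. Pseudolocality gives uniform estimates up to $t=0$ on compact subsets of the cone minus its tip. So the limit flow converges to the cone metric there as $t\to0$. This region contains $\{F\ge Ct\}$, because $\partial_tF$ is bounded. This proves (4).

### 5.5. Necessity

Let a flow satisfy (1) and (2). Fix a small $c$ and rescale the flow by $1/4c$. On $\{\frac12\le r\le\frac32\}$, where $r=2\sqrt{F_0}$ is taken after rescaling, (1.1) gives $0.9\le|\nabla r|\le1.1$ and $|\nabla^2r|\le3$.

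Let $\zeta$ be nondecreasing with $\zeta'\le1$, equal to the identity on $[\frac23,\frac43]$, and locally constant outside $[\frac12,\frac32]$. Extend $\zeta(r)$ by a constant to $M\setminus\operatorname{Im}\Psi$. Solve the heat equation with this initial value from times $t_j\to0$, and pass to a limit $z$. Then $z$ is smooth up to $t=0$ on $\operatorname{Im}\Psi$, and on all of $M$
$$|\nabla z|\le2,\qquad|\nabla^2z|\le C_0t^{-1/2},\qquad|z(t)-z(0)|\le C_0\sqrt t .$$
Here $C_0$ depends only on $A$. Put $d=\frac14-|z-1|$.

**Claim.** *There are $B$ and $L$, depending only on $A$, such that $d\,|\nabla^2z|\le B$ and $|\nabla z|\ge\frac12$ wherever $d\ge L\sqrt t$.*

For large $L$, this region lies in a fixed compact part of $\operatorname{Im}\Psi$, so the claim holds for a short time. Let $(x_0,t_0)$ be a first point of equality, and put $d_0=d(x_0,t_0)\ge L\sqrt{t_0}$.

For $t\le t_0/2$ the claim holds on $\{d\ge3d_0/4\}$. Apply Lemma 3.2 to $\nabla^2z$ on slabs of half-width $d_0/8$. At time $t_0/2$ we obtain
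$$|\nabla^2z|\le\big(C_0+C(B)/L\big)/d_0\quad\text{on }\{d\ge7d_0/8\}.$$

On $[t_0/2,t_0]$ we have $(\partial_t-\Delta)|\nabla^2z|\le C_0|\nabla^2z|/t$. The function $(z-z(x_0,t_0))^2+8(t-t_0/2)$ is a supersolution of the heat equation. The maximum principle therefore gives
$$|\nabla^2z|\le\frac{C_0+C(B)/L}{d_0}+\frac{C_0}{d_0^2\sqrt{t_0}}\Big((z-z(x_0,t_0))^2+8t_0\Big).$$
Thus $d_0|\nabla^2z|(x_0,t_0)\le C_0+C(B)/L$.

The same bounds and interior estimates give, along the worldline of $x_0$,
$$|\partial_t|\nabla z|^2|=2|\langle\nabla z,\Delta\nabla z\rangle|\le C(B)/(d_0\sqrt t).$$
So $|\nabla z|^2(x_0,t_0)\ge0.8-C(B)/L$. Choosing first $B$ and then $L$ large gives a contradiction, which proves the claim.

Consequently $\{|z-1|\le\frac18,\ t\le t_0\}$ is an $(A,B)$-slab for some $t_0>0$ independent of $c$. Lemma 3.1(b) shows that the links are uniformly neckless. This completes the proof of Theorem 1.1. $\square$

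## 6. Cones of positive isotropic curvature

We use the following facts. Nonnegative isotropic curvature is preserved by Hamilton's ODE [BS]. The normalised Ricci flow of a closed PIC1 metric converges to constant curvature [Br1]. For $n\ge5$, nonnegative isotropic curvature implies $|\operatorname{Rm}|\le C_nR$. Indeed, if $R=0$ then all isotropic curvatures vanish. So the Weyl tensor vanishes and any four eigenvalues of the Schouten tensor sum to zero, which forces $\operatorname{Rm}=0$.

The next inequality is known under the weakly PIC1 condition; see [CLL, Proposition 2.1], where it is credited to Zhao–Zhu.

**Lemma 6.1.** *If $n\ge6$ and the isotropic curvature is nonnegative, then $2\langle\operatorname{Rm}(h),h\rangle\le R|h|^2$.*

*Proof.* Diagonalise $h$, with eigenvalues $\lambda_i$, and let $K_{ik}$ be the sectional curvatures of the coordinate planes. Then
$$R|h|^2-2\langle\operatorname{Rm}(h),h\rangle=2\sum_{i<k}K_{ik}\Big((\lambda_i-\lambda_k)^2+\sum_{m\ne i,k}\lambda_m^2\Big).$$
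For distinct $i,j,k,l$ we have $K_{ik}+K_{il}+K_{jk}+K_{jl}\ge0$. Put $N=n-2\ge4$. Let $\mu$ and $V$ be the mean and variance of the remaining $n-4$ eigenvalues, and give this inequality the nonnegative weight
$$w=(\lambda_i+\lambda_j-\lambda_k-\lambda_l)^2+N\mu^2+\Big(N-2-\frac2{N-3}\Big)V .$$

Fix $i,k$. Let $\bar\lambda$ and $s^2$ be the mean and variance of the other $N$ eigenvalues. Averaging over $j,l$ sends
$$(\lambda_i+\lambda_j-\lambda_k-\lambda_l)^2\mapsto(\lambda_i-\lambda_k)^2+\frac{2Ns^2}{N-1},$$
$$\mu^2\mapsto\bar\lambda^2+\frac{2s^2}{(N-1)(N-2)},\qquad V\mapsto\frac{N(N-3)s^2}{(N-1)(N-2)} .$$
So the average of $w$ is $(\lambda_i-\lambda_k)^2+N\bar\lambda^2+Ns^2$. This is the bracket multiplying $K_{ik}$ above. Summing the weighted inequalities proves the lemma. $\square$

On an expander we have the Hardy inequality $\int|\nabla h|^2e^f\ge\int(R+\frac n2)|h|^2e^f$ [MW]. Lemma 6.1 therefore gives
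$$Q(h)\ge\frac n2\int|h|^2e^f.\tag{6.1}$$

*Proof of Theorem 1.3.* **Approximation.** Each link can be joined to a small round sphere through links whose cones have positive isotropic curvature. To do so, scale the link down sufficiently and follow the normalised Ricci flow.

Cut $g_Z$ off to the cone at scale $r_k$, and follow this path slowly in $\log r$. End with a warped product $dr^2+r^2a(\log r)^2g_{S^{n-1}}$. Here $a$ equals $1$ for very small $r$ and then decreases slowly, concavely at first. Where $a$ is concave the curvature operator is nonnegative. Elsewhere the metric is close to a cone of positive isotropic curvature.

The resulting metrics have nonnegative isotropic curvature on $\mathcal B$, and positive isotropic curvature near $\partial\mathcal B$. They satisfy the last condition of Definition 3.1. They also have bounded geometry at scale $r$, uniformly in $k$. By Hamilton's maximum principle, the isotropic curvature stays nonnegative on $\mathcal B$ for a uniform time.

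**A priori estimate.** We repeat the proof of Theorem 3.1, assuming (H1) and (H3). Step 1 is unchanged.

*Step 2.* Pseudolocality gives control at scale $\sqrt{F_0}$, and $|\operatorname{Rm}|\le C/F_0$, on $\{F_0\ge\Gamma_0t\}$. There $|F-F_0|\le Ct$. The maximum principle gives $F\le(\Gamma_0+C)t$ on the complement. So for a fixed $\Gamma$, the flow is uniformly controlled on $\{F\ge\Gamma t\}$, with $|\operatorname{Rm}|\le C/F$. The components of $\{F=\Gamma t\}$ have diameter at most $C\sqrt t$.

*Step 3.* On $U$, (3.1) and $|\operatorname{Rm}|\le C_nR$ give $|\operatorname{Rm}|\le C/t$. Also $\Delta F=u+\operatorname{tr}P\ge1$. By Laplacian comparison there is $\beta>0$ such that, for any $x$,
$$F-\beta t\sqrt{1+\operatorname{dist}(x,\cdot)^2/t}$$
has no interior maximum in $U$. Since $0\le F\le\Gamma t$ on $U$, every $x\in U$ lies within $(1+\Gamma/\beta)\sqrt t$ of $\partial U$. The diameter and injectivity radius bounds follow as before.

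*Step 4.* On $\{|F-c|\le c/2\}$ we have $(\partial_t-\Delta)|P|\le C|P|/c$. Comparison with
$$e^{Ct/c}\Big(\varepsilon+4m(\lambda)\frac{(F-c)^2+Cct}{c^2}\Big)$$
proves (3.3). The limit expander has nonnegative isotropic curvature. So the argument concludes with the weight $t^{-n/2}e^f$ and with (6.1) in place of Lemma 2.1.

The arguments of §§5.2–5.4 now give the theorem. $\square$

## References

- [AC] G. Anderson, B. Chow, *A pinching estimate for solutions of the linearized Ricci flow system on 3-manifolds*, Calc. Var. 23 (2005).
- [BC] R. Bamler, E. Chen, *Degree theory for 4-dimensional asymptotically conical gradient expanding solitons*, arXiv:2305.03154.
- [BCW] R. Bamler, E. Cabezas-Rivas, B. Wilking, *The Ricci flow under almost non-negative curvature conditions*, Invent. Math. 217 (2019).
- [Br1] S. Brendle, *A general convergence result for the Ricci flow in higher dimensions*, Duke Math. J. 145 (2008).
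- [Br2] S. Brendle, *Ancient solutions to the Ricci flow in dimension 3*, Acta Math. 225 (2020).
- [BS] S. Brendle, R. Schoen, *Manifolds with 1/4-pinched curvature are space forms*, J. Amer. Math. Soc. 22 (2009).
- [CHL] L. Chen, M. Hallgren, L. Lavoyer, *Expanding soliton models for Kähler–Ricci flow near conical singularities*, arXiv:2604.04223.
- [CLL] P.-Y. Chan, L. Lavoyer, M.-C. Lee, *Weak stability of Ricci flow with almost WPIC1 curvature*, arXiv:2611.16910.
- [CLP] P.-Y. Chan, M.-C. Lee, L. Peachey, *Expanding Ricci solitons coming out of weakly PIC1 metric cones*, preprint (2024).
- [De] A. Deruelle, *Smoothing out positively curved metric cones by Ricci expanders*, Geom. Funct. Anal. 26 (2016).
- [DL] A. Deruelle, T. Lamm, *Weak stability of Ricci expanders with positive curvature operator*, Math. Z. 286 (2017).
- [GS] P. Gianniotis, F. Schulze, *Ricci flow from spaces with isolated conical singularities*, Geom. Topol. 22 (2018).
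- [Ha] R. Hamilton, *Non-singular solutions of the Ricci flow on three-manifolds*, Comm. Anal. Geom. 7 (1999).
- [Hr] P. Hartman, *Geodesic parallel coordinates in the large*, Amer. J. Math. 86 (1964).
- [KL] H. Koch, T. Lamm, *Geometric flows with rough initial data*, Asian J. Math. 16 (2012).
- [Ko] N. Koiso, *Nondeformability of Einstein metrics*, Osaka J. Math. 15 (1978).
- [La] Y. Lai, *Ricci flow under local almost non-negative curvature conditions*, Adv. Math. 343 (2019).
- [Lv] L. Lavoyer, *Ricci flow from spaces with edge type conical singularities*, arXiv:2305.00344.
- [MW] O. Munteanu, J. Wang, *Analysis of weighted Laplacian and applications to Ricci solitons*, Comm. Anal. Geom. 20 (2012).
- [Pe] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.
- [Si] M. Simon, *Ricci flow of non-collapsed three manifolds whose Ricci curvature is bounded from below*, J. Reine Angew. Math. 662 (2012).
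- [ST] M. Simon, P. Topping, *Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces*, Geom. Topol. 25 (2021).
- [TY] P. Topping, H. Yin, *Uniqueness of Ricci flows from nonatomic Radon measures on Riemann surfaces*, Proc. Lond. Math. Soc. 128 (2024).
- [Ya] T. Yamaguchi, *Collapsing and pinching under a lower curvature bound*, Ann. of Math. 133 (1991).
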